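\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,latexsym}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\N}{\mathbf{N}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Oh}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\eps}{\epsilon}
\newcommand{\dist}{{\rm dist}}
\newcommand{\Spec}{{\rm Spec}}
\newcommand{\HS}{{\rm HS}}
\renewcommand{\Re}{{\rm Re}\,}
\renewcommand{\Im}{{\rm Im}\,}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newenvironment{proof}{\medskip\noindent{\em Proof:}}{\hfill$\Box$\medskip}
\newcommand{\Remark}{\medskip\noindent{\em Remark}}

\begin{document}

\begin{center}
\Large {\bf Boundary spectral behaviour for analytic semiclassical operators in dimension three and higher}
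\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\medskip
\noindent {\bf AMS Subject Classification:} 35P20, 35S05, 37J40, 81Q12

\vspace*{.6cm}
\noindent
{\bf Abstract}: We study the eigenvalues of an analytic non-selfadjoint semiclassical operator in a disc of small radius $r$, independent of $h$, around a non-degenerate critical value on the boundary of the pseudospectrum. In dimension three, under generic conditions, a Bohr--Sommerfeld rule gives all of them except for a proportion $\Oh(r^\infty)$, and they obey a Weyl law determined by the complex Birkhoff normal form. In every dimension we obtain the leading term of this law, on average in $h$, for Schr\"odinger operators with sectorial potentials.

\section{Introduction and main results}

The model for this paper is the $n$-dimensional version of the non-selfadjoint harmonic oscillator of Davies~\cite{Da},
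$$
P(h)=-h^2\Delta+\frac14\sum_{\nu=1}^n\lambda_\nu^2x_\nu^2,\qquad |\arg\lambda_\nu|<\pi/4 .
$$
The range of its symbol, which is the semiclassical pseudospectrum in the sense of~\cite{DSZ}, is the sector generated by $1,\lambda_1^2,\ldots,\lambda_n^2$. Its eigenvalues are the points $h\lambda\cdot(k+\frac12)$, $k\in\N^n$, and they fill the sector generated by $\lambda_1,\ldots,\lambda_n$. After multiplication by $h^n$, their counting measure converges to the image of the Lebesgue measure on $\R^n_+=[0,\infty)^n$ under $I\mapsto\lambda\cdot I$. We ask how much of this picture survives, in a disc around the vertex that does not shrink with $h$, when the symbol also has terms of higher order.

In shrinking discs the answer is known in all dimensions. See~\cite{HPS} for discs of radius $\Oh(h)$, and~\cite{Sj92},~\cite{KaKe} for the Birkhoff normal form method, which reaches the radius $h^\delta$. For a fixed disc and $n=1$, Hitrik~\cite{Hi} proved that all eigenvalues of an analytic operator are given by a Bohr--Sommerfeld rule. Exponentially accurate versions are due to Hitrik and Zworski~\cite{HZ} and to Reguer~\cite{Re}. For $n=2$, Melin and Sj\"ostrand~\cite{MeSj2} found that complex frequencies remove the small divisors, so that whole $h$-independent regions of the spectrum can again be described; see also~\cite{Sj03},~\cite{GV}, and~\cite{HSVu},~\cite{HiSj} for small perturbations of selfadjoint operators. After a small random perturbation one has, in any dimension, the Weyl law of the real phase space~\cite{HaSj}. That law is false for the model above.

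We know of no result of this kind for a given non-integrable operator with $n\geq3$, when the $\lambda_\nu$ have different arguments. There are two obstacles. Small divisors return, since three complex numbers are linearly dependent over $\R$. Moreover, the quasimodes that KAM theory provides do not locate eigenvalues of a non-normal operator.

\medskip
Let $n\geq2$, write $X=(x,\xi)$, and let $m\geq1$ be a smooth order function on $\R^{2n}$, with $m(X)\leq C_0\langle X-Y\rangle^{N_0}m(Y)$. We denote by $\cA(\sigma)$ the Banach space of holomorphic functions $a$ in the tube $\cT_\sigma=\{X\in\C^{2n};\,|\Im X|<\sigma\}$, with the norm $\sup|a(X)|/m(\Re X)$. We consider an operator $P=P^w(x,hD_x;h)$ on $L^2(\R^n)$, whose domain is the Sobolev space $H(m)$, and such that for some $\sigma>0$,
\begin{equation}\label{sym}
P(X;h)\sim\sum_{j=0}^\infty h^jp_j(X)\quad\hbox{in }\cA(\sigma).
\end{equation}
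As in~\cite{Hi}, we assume that $p=p_0$ is elliptic at infinity and takes the value under study at a single point, where it has an elliptic quadratic part. Placing the point and the value at the origin, we write this as
\begin{equation}\label{ell}
C^{-1}\min(|X|^2,1)\,m(X)\leq|p(X)|\leq C\min(|X|^2,1)\,m(X),\qquad X\in\R^{2n}.
\end{equation}
Let $q$ be the quadratic part of $p$. Since $n\geq2$, some multiple of $q$ has a positive definite real part~\cite[Lemma 3.1]{Sj74}, and we normalize $P$ so that $\Re q>0$. Thus $0$ is a boundary point of $p(\R^{2n})$. For small $r>0$ and $h$ small enough, $P+r$ is invertible, and the spectrum of $P$ near $0$ is discrete by Fredholm theory. Eigenvalues will always be counted with their algebraic multiplicities.

The Hamilton field $H_q$ has eigenvalues $\pm i\lambda_1,\ldots,\pm i\lambda_n$, with $\Re\lambda_\nu>0$. We assume that
\begin{equation}\label{nonres}
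\ell\cdot\lambda\neq0,\qquad 0\neq\ell\in\Z^n .
\end{equation}
A formal complex canonical transformation then reduces $p$ to its Birkhoff normal form. This is a uniquely determined power series
$$
b(I)=\lambda\cdot I+\frac12AI\cdot I+\ldots,\qquad I_\nu=\frac12(x_\nu^2+\xi_\nu^2).
$$
We also write $b$ for a smooth function with this Taylor series. Let $\mu_b$ be the image under $b$ of the Lebesgue measure on a small neighborhood of $0$ in $\R^n_+$.

When $n=3$, we make one further assumption:
\begin{equation}\label{twist}
\begin{array}{l}
\hbox{The maps }\ y\mapsto\lambda\cdot y\ \hbox{ and }\ y\mapsto Av\cdot y\ \hbox{ from $\R^3$ to $\C$ are both onto,}\\
\hbox{where $v\in\R^3$ is a unit vector with $\lambda\cdot v=0$.}
\end{array}
\end{equation}
This is an open and dense condition on $(\lambda,A)$. We write $D(z,r)$ for an open disc in $\C$.

\begin{theo}\label{thm1}
Let $n=3$ and assume {\rm(\ref{sym})--(\ref{twist})}. For every $N$ and every sufficiently small $r>0$, there is a compact set $\cK\subset\overline{D(0,r)}$, independent of $h$, with
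$$
{\rm area}\,(D(0,r)\setminus\cK)\leq r^N,
$$
and a function $G(I;h)\sim\sum_{j\geq0}h^jG_j(I)$ in $C^\infty(\Delta_r)$, $\Delta_r=\{I\in\R_+^3;\,\sum I_\nu\leq Cr\}$, with $|G_0-b|\leq r^N$, such that the following holds. For every $\delta\in(0,1)$, the eigenvalues of $P$ in $\cK+D(0,h^\delta)$ are given by
$$
z_k=G\left(h(k+\tfrac12);h\right)+\Oh(h^\infty),\qquad k\in\N^3,\quad h(k+\tfrac12)\in\Delta_r .
$$
\end{theo}

The precise meaning is as follows. Let $L\geq5$, let $h$ be small, and form the union of the discs of radius $h^L$ centered at the points $G(h(k+\frac12);h)$. This union contains all eigenvalues in $\cK+D(0,h^\delta)$, and each of its components meeting that set contains as many eigenvalues as centers. The components have diameter $\Oh(h^{L-3})$.

The next result accounts for the rest of the spectrum. Notice that $\mu_b(D(0,r))$ is of the order $r^3$.

\begin{theo}\label{thm2}
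Under the same assumptions, the measures $h^3\sum_{z\in\Spec(P)}\delta_z$ are bounded near $0$, and for every $N$ there is a constant $C_N$ such that all their weak limits $\mu$, as $h\to0$, satisfy
$$
|\mu-\mu_b|(D(0,r))\leq C_Nr^N
$$
for small $r$. In particular, for all Borel sets $\Omega\subset D(0,r)$ with boundary of area zero,
$$
\limsup_{h\to0}\left|h^3\,\#(\Spec(P)\cap\Omega)-\mu_b(\Omega)\right|\leq C'_Nr^N .
$$
For small $h$, at most $r^Nh^{-3}$ eigenvalues in $D(0,r)$ lie outside the set $\cK+D(0,h^\delta)$ of Theorem {\rm\ref{thm1}}.
\end{theo}

Our last result holds in all dimensions and does not use (\ref{twist}). Let $V$ be holomorphic and $\Oh(\langle x\rangle^\alpha)$ in a tube around $\R^n$, for some $\alpha\geq2$, and assume that
\begin{equation}\label{pot}
V(0)=0,\qquad V'(0)=0,\qquad \Re V(x)\geq(|x|^2+|x|^\alpha)/C,\quad x\in\R^n .
\end{equation}

\begin{theo}\label{thm3}
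Let $n\geq2$ and $P(h)=-h^2\Delta+V$, and assume {\rm(\ref{nonres})} and {\rm(\ref{pot})}. There is a constant $C$ such that for all small $r>0$ and all Lipschitz functions $\psi$ supported in the unit disc,
$$
\limsup_{h_0\to0}\frac1{h_0}\int_{h_0}^{2h_0}\Bigg|\Big(\frac hr\Big)^n\!\!\sum_{z\in\Spec(P(h))}\!\!\psi\Big(\frac zr\Big)-\int_{\R^n_+}\psi(\lambda\cdot I)\,dI\Bigg|\,dh\leq Cr\,{\rm Lip}(\psi).
$$
\end{theo}

As an illustration, add $|x|^4$ to the potential of the model operator. Averaging over the tori gives
$$
b(I)=\lambda\cdot I+4\Big(\sum I_\nu/\lambda_\nu\Big)^2+2\sum(I_\nu/\lambda_\nu)^2+\ldots .
$$
If $\lambda=(1,2,\lambda_3)$ with $\lambda_3$ non-real, then $v$ is proportional to $(2,-1,0)$ and $Av$ to $(20,5,12/\lambda_3)$, so that (\ref{twist}) holds. By analyticity, Theorems \ref{thm1} and \ref{thm2} apply to this operator for almost every $\lambda$ with $|\arg\lambda_\nu|<\pi/4$. In any dimension, Theorem \ref{thm3} applies to it for almost every such $\lambda$.

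\Remark. We do not prove that the weak limit in Theorem \ref{thm2} is unique, only that it is determined modulo $\Oh(r^\infty)$. We do not know whether the average over $h$ can be removed from Theorem \ref{thm3}.

\medskip
The first two theorems rest on a dimension count. With complex frequencies, both the energy condition $b(I)=z$ and a resonance condition $\ell\cdot\nabla b(I)=0$ consist of two real equations. In $\R^3$ they define curves, and for most $z$ these curves do not meet. For such $z$, a complex KAM iteration puts the operator in normal form along the {\em whole} energy surface, and this controls the resolvent. The third theorem uses subharmonicity with respect to a complex $h$.

We borrow several ideas. Smooth normal forms over Cantor sets are familiar in the selfadjoint case~\cite{Poe},~\cite{Pop}. Exact conjugations by exponentials of analytic symbols appear in~\cite{BGP} and~\cite{AR}. Upper bounds obtained after a complex deformation of the phase space come from~\cite{MeSj1}, and subharmonicity in a parameter has been used to get lower bounds for resonances~\cite{Ch}.

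\section{Proof of Theorem 1.1}

We use freely the Weyl calculus in the classes $S(m)$, including the functional calculus and the Weyl law for selfadjoint operators~\cite[Chapters 7--9]{DiSj}. A symbol is called classical if it has an expansion in powers of the Planck constant. Two operators are called similar if they are conjugated by an isomorphism of $L^2$ which is also an isomorphism of $H(m)$. No uniformity in $h$ is required, and similar operators have the same eigenvalues. We write $\{a,b\}=H_ab$. The dimension is arbitrary up to and including Proposition \ref{birk}.

\begin{prop}\label{conj}
There is a constant $C_*$, depending only on $n,C_0,N_0$, with the following property. Let $0<\sigma\leq1$, and let $S$ be holomorphic in $\cT_\sigma$, with $|S(X)|\leq\eta e^{-|\Re X|}$ and $\eta\leq\sigma^{C_*}/C_*$. Then for $0<h\leq1$ and $a\in\cA(\sigma)$,
$$
e^{iS^w/h}\,a^w\,e^{-iS^w/h}=(\cC_ha)^w .
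$$
Here $\cC_h:\cA(\sigma)\to\cA(\sigma/4)$ is smooth in $h\in[0,1]$, $\cC_0a=a\circ\exp H_S$, and
$\|\partial_h^k(\cC_h-1)\|\leq C_k\eta\sigma^{-C_k}$ for all $k\geq0$.
\end{prop}

\begin{proof}
Write $S(X)=\int e^{iX\cdot Y}\widehat S(Y)\,dY$. A shift of contour gives $|\widehat S(Y)|\leq C\eta e^{-3\sigma|Y|/4}$. Let $Y'$ be the constant Hamilton field of $X\mapsto X\cdot Y$. The two Weyl products of $e^{iX\cdot Y}$ and $a$ are $e^{iX\cdot Y}a(X\pm hY'/2)$. Hence $(i/h)[S^w,a^w]$ has the symbol
$$
L_ha(X)=i\int\!\!\int_{-1/2}^{1/2}\widehat S(Y)e^{iX\cdot Y}(Y'\cdot\nabla a)(X+thY')\,dt\,dY,
$$
and $L_0=H_S$. The shift $thY'$ is real and changes $m$ at most by a factor $C\langle Y\rangle^{N_0}$. By Cauchy's inequalities,
$$
\|\partial_h^kL_h\|_{\cA(s)\to\cA(s')}\leq C_k\eta\sigma^{-2n-N_0-k-1}(s-s')^{-k-1},\qquad 0<s'<s\leq\sigma/2 .
$$
Dividing $[\sigma/4,\sigma/2]$ into $j$ equal parts, we get $\|L_h^j\|/j!\leq(C\eta\sigma^{-2n-N_0-2})^j$, so $\cC_h=\sum L_h^j/j!$ converges geometrically. The derivative $\partial_h^k(L_h^j)$ is a sum of at most $j^k$ products, each with at most $k$ differentiated factors. We allow a loss of width $\sigma/8k$ for each of these factors and $\sigma/8j$ for each of the others, and the bounds on the derivatives follow.

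Finally, $a_t=\sum t^jL_h^ja/j!$ satisfies $\partial_ta_t^w=(i/h)[S^w,a_t^w]$, and $S^w$ maps ${\cal S}'$ into ${\cal S}$. Therefore $e^{-itS^w/h}a_t^we^{itS^w/h}$ is independent of $t$. For $h=0$, $a_t$ is the Taylor series of $a\circ\exp(tH_S)$.
\end{proof}

We first use this to normalize finitely many Taylor coefficients of $p$. Let $s$ be a complex homogeneous polynomial of degree $d\geq2$, and put $S(X)=s(X)e^{-X^2/\rho^2}$, where $0<\rho\leq\min(\sigma,1)$. The substitution $X\to\rho X$ replaces $h$ by $h/\rho^2$ and $S$ by $\rho^{d-2}s(X)e^{-X^2}$. It makes the symbol of $P$ holomorphic in $\cT_1$, and it does not increase $C_0$ or $N_0$. So Proposition \ref{conj} applies when $\eta=\rho^{d-2}\|s\|$ is below a fixed threshold. The conjugated operator satisfies (\ref{sym}) in a thinner tube and has the principal symbol $p\circ\exp H_S$, where
$$
|\exp H_S(X)-X|\leq C\eta|X|e^{-|X|^2/2\rho^2},\qquad X\in\R^{2n}.
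$$
Choose $\rho_1>0$ such that $|\nabla p|\leq C_q|X|$ for complex $|X|\leq2\rho_1$ and $|p|\geq|X|^2/C_q$ for real $|X|\leq\rho_1$, with $C_q$ depending only on $q$. If $\eta$ is small in terms of $C_q$ alone, the principal symbol changes by at most $|p|/2$ for $|X|\leq\rho_1$. The same is true for $|X|\geq\rho_1$ once $\rho$ is small enough. Thus (\ref{ell}) is preserved.

When $d=2$, this step replaces $q$ by $q\circ\exp H_s$, and the allowed size of $s$ depends only on $q$, not on the width of the tube. To reach $\lambda\cdot I$ we use~\cite[Proposition 2.1]{HSV}, which goes back to~\cite{Sj74}. As the $\lambda_\nu$ are distinct, it gives a complex linear canonical transformation $\kappa_0$ such that
$$
q\circ\kappa_0^{-1}=i\sum\lambda_\nu x_\nu\xi_\nu,\qquad \kappa_0(\R^{2n})=\Lambda_{\Phi_0}:=\{(x,\tfrac2i\partial_x\Phi_0(x));\,x\in\C^n\},
$$
where $\Phi_0$ is a strictly plurisubharmonic quadratic form. Put $\Phi_t=(1-t)\Phi_0+t|x|^2/2$. On $\Lambda_{\Phi_t}$ the symplectic form is real and non-degenerate, and $q\circ\kappa_0^{-1}=2\sum\lambda_\nu x_\nu\partial_{x_\nu}\Phi_t$. This expression is affine in $t$ and has a positive definite real part for $t=0$ and $t=1$. Since the real symplectic group is connected, we can join $\kappa_0$ to
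$$
\kappa_1(y,\eta)=2^{-1/2}(y-i\eta,\eta-iy)
$$
by a continuous family of complex linear canonical maps $\kappa_t$ with $\kappa_t(\R^{2n})=\Lambda_{\Phi_t}$. The forms $q\circ\kappa_0^{-1}\circ\kappa_t$ have positive definite real parts, and the last one is $\lambda\cdot I$. By compactness, finitely many steps with $d=2$ cover this path.

When $d\geq3$, any $s$ is allowed if $\rho$ is small, and the step changes $p$ by $\{s,\lambda\cdot I\}+\Oh(|X|^{d+1})$. The monomials in $x_\nu\pm i\xi_\nu$ are eigenvectors of $H_{\lambda\cdot I}$, with eigenvalues $i\ell\cdot\lambda$. By (\ref{nonres}), we can remove one degree at a time all terms that are not polynomials in $I$. We have proved:

\begin{prop}\label{birk}
For every $N'$, $P$ is similar to an operator which satisfies {\rm(\ref{sym})} in a thinner tube, as well as {\rm(\ref{ell})}, and whose principal symbol is $b_{N'}(I)+\Oh(|X|^{2N'+2})$. Here $b_{N'}$ is the Taylor polynomial of $b$ of degree $N'$.
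\end{prop}

\Remark. If $P$ depends continuously on a parameter and (\ref{nonres}) holds for each of its values, the construction is locally uniform in that parameter. Indeed, the $\lambda_\nu$ being distinct, the matrix normalizing $q$ can be chosen to depend continuously on it.

\bigskip
From here to the end of Section 3 we let $n=3$. Fix $N\geq2$, let $r>0$ be small, and put
$$
K=r^{-N},\qquad M_0=10C_*+100,\qquad N'=(M_0+1)N+1 .
$$
After an application of Proposition \ref{birk}, the substitution $X\to\sqrt rX$ turns $r^{-1}P$ into an operator with the Planck constant $\hbar=h/r$, the weight $m_r(X)=m(\sqrt rX)$, and the principal symbol $f(X)=r^{-1}p(\sqrt rX)$. Choose $R\geq1$ such that $\Re\lambda\cdot I\geq10$ for real $|X|\geq R/2$, and put $b^r(I)=r^{-1}b_{N'}(rI)$. For small $r$ we have
\begin{equation}\label{init}
|f|\leq K\langle X\rangle^{N_0}\ \hbox{ in }\cT_1,\qquad |f-b^r(I)|\leq K^{-M_0-1}\ \hbox{ for complex }|X|\leq25R,
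\end{equation}
\begin{equation}\label{far}
|f|\geq\max(9,m_r/C)\ \hbox{ for real }|X|\geq R/2 .
\end{equation}
Up to and including Proposition \ref{meas}, a constant denoted by $C$ is independent of $r$ and of the step of the iteration, and $K$ is assumed to be large.

Let $\Gamma_\theta=\exp(\sum\theta_\nu H_{I_\nu})$ be the action of the torus by rotations, and let
$$
\Pi_\ell F=(2\pi)^{-3}\int_{[0,2\pi]^3}F\circ\Gamma_\theta\,e^{-i\ell\cdot\theta}\,d\theta,\qquad\ell\in\Z^3,\qquad|\ell|=\sum|\ell_\nu| .
$$
A smooth invariant function $g$ is a smooth function of $I$, and its gradient $\omega$ with respect to $I$ is given by
$$
\omega_\nu=x_\nu^{-1}\partial_{x_\nu}g=\int_0^1(\partial_{x_\nu}^2g)(\ldots,tx_\nu,\ldots)\,dt .
$$
Thus one derivative in $I$ costs two derivatives in $X$. If $g$ is holomorphic in a tube then so is $\omega$, and
$$
\{g,\Pi_\ell F\}=i(\ell\cdot\omega)\Pi_\ell F .
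$$
For an invariant set $E\subset\R^6$ we introduce
$$
\|F\|_{E,\sigma,s}=\sum_\ell e^{s|\ell|}\sup\{|\Pi_\ell F(X)|;\ X\in\C^6,\ \dist(X,E)<\sigma\}.
$$
The Poisson bracket adds the indices $\ell$. Hence, by Cauchy's inequalities,
$$
\|\{F,F'\}\|_{E,\sigma'',s}\leq\frac{C\|F\|_{E,\sigma,s}\|F'\|_{E,\sigma',s}}{(\sigma-\sigma'')(\sigma'-\sigma'')},
$$
and subdividing the widths as before, we get
\begin{equation}\label{lie}
\|H_S^kF\|_{E,\sigma/4,s}\leq k!\left(C\sigma^{-2}\|S\|_{E,\sigma,s}\right)^k\|F\|_{E,\sigma/2,s}.
\end{equation}

The parameters of the iteration are
$$
K_j=2^jK,\qquad\sigma_j=K_j^{-10},\qquad d_j=K_j^{-6},\qquad t_\ell=(K+|\ell|)^{-4},
$$
$$
s_0=1,\quad s_{j+1}=s_j-K_j^{-1/2},\qquad\eps_0=K^{-M_0},\quad\eps_{j+1}=\eps_j/K_j .
$$
We have $s_j\geq1/2$ and $e^{-K_j}\leq\eps_j\leq K_j^{-M_0}$, and $\eps_j=\Oh(K_j^{-\infty})$ as $j\to\infty$.

Starting from $f_0=f$ and $E_0=\{X\in\R^6;\,|X|\leq2R\}$, we shall construct functions $f_j$, holomorphic in $\cT_{\sigma_j}$, and a decreasing sequence of invariant sets $E_j$. Write $g_j=\Pi_0f_j$ and $u_j=f_j-g_j$, and let $\omega_j$ be the gradient of $g_j$ with respect to $I$. The inductive statements are
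\begin{equation}\label{ind1}
\|u_j\|_{E_j,\sigma_j,s_j}\leq\eps_j,
\end{equation}
\begin{equation}\label{ind2}
|f_{i+1}-f_i|\leq K_i^{26}\eps_i\quad\hbox{in }\cT_{\sigma_i/4},\qquad i<j .
\end{equation}
For $j=0$, we shift the contour in the definition of $\Pi_\ell$ to $|\Im\theta_\nu|=2$. By (\ref{init}), this bounds $\Pi_\ell f$, $\ell\neq0$, by $K^{-M_0-1}e^{-2|\ell|}$ within distance $\sigma_0$ of $E_0$, and (\ref{ind1}) follows.

Assume that (\ref{ind1}) and (\ref{ind2}) hold. Then $|f_j|\leq2K\langle X\rangle^{N_0}$ in $\cT_{\sigma_j}$, and $g_j$, $\omega_j$, $\nabla\omega_j$ are bounded by $C$ within distance $\sigma_j/2$ of $E_0$. Put
\begin{align*}
U_j&=\{X\in\R^6;\ \dist(X,\R^6\setminus E_j)\geq d_j,\ \ |\ell\cdot\omega_j(X)|\geq t_\ell/2\ \hbox{ for }0<|\ell|\leq K_j\},\\
E_{j+1}&=\{X\in\R^6;\ \dist(X,\R^6\setminus U_j)\geq d_j\}.
\end{align*}
Our conjugations must be analytic on the whole phase space. We therefore replace the inverses of the small divisors by the entire invariant functions
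$$
\varphi_\ell(X)=(\pi\sigma_j^2)^{-3}\int_{U_j}e^{-(X-Y)^2/\sigma_j^2}\,\frac{dY}{\ell\cdot\omega_j(Y)},\qquad0<|\ell|\leq K_j .
$$
In $\cT_{\sigma_j}$, the modulus of the Gaussian is at most $e\cdot e^{-|\Re X-Y|^2/\sigma_j^2}$, so that
\begin{equation}\label{phi1}
|\varphi_\ell(X)|\leq CK_j^4\exp\left(-\dist(\Re X,U_j)^2/2\sigma_j^2\right).
\end{equation}
The normalized Gaussian has integral $1$ over $\R^6$, also for complex $X$. If $\dist(X,E_{j+1})<\sigma_j/2$, we write $\omega_j(X)=\omega_j(Y)+\Oh(|X-Y|)$ in the integral and get
\begin{equation}\label{phi2}
|1-(\ell\cdot\omega_j(X))\varphi_\ell(X)|\leq CK_j^5\sigma_j+Ce^{-d_j^2/8\sigma_j^2}\leq CK_j^{-5}.
\end{equation}

We define
$$
S_j=-i\sum_{0<|\ell|\leq K_j}\varphi_\ell\,\Pi_\ell f_j,\qquad f_{j+1}=f_j\circ\exp H_{S_j},
$$
and claim that
\begin{equation}\label{Sj}
|S_j(X)|\leq CK_j^4\eps_je^{-|\Re X|},\qquad X\in\cT_{\sigma_j}.
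\end{equation}
If $\Re X\in E_j$, this follows from (\ref{ind1}) and (\ref{phi1}). Otherwise $\dist(\Re X,U_j)\geq\max(d_j,|\Re X|-2R)$, and the exponential in (\ref{phi1}) is at most $Ce^{-K_j^8/4}e^{-2|\Re X|}$. The polynomial bound on $f_j$ is then sufficient.

By (\ref{Sj}), the flow of $H_{S_j}$ maps $\cT_{\sigma_j/4}$ into $\cT_{\sigma_j/2}$ for times up to $1$. In the latter tube we have $|\{S_j,f_j\}|\leq CK_j^{25}\eps_j$. This gives (\ref{ind2}) for $i=j$. Next, we expand $f_{j+1}$ in a Lie series:
$$
f_{j+1}-g_j=\sum_{0<|\ell|\leq K_j}\big(1-(\ell\cdot\omega_j)\varphi_\ell\big)\Pi_\ell u_j+\sum_{|\ell|>K_j}\Pi_\ell u_j+\{S_j,u_j\}+\sum_{k\geq2}\frac{H_{S_j}^kf_j}{k!}.
$$
Since $\|S_j\|_{E_{j+1},\sigma_j,s_j}\leq CK_j^4\eps_j$, the estimates (\ref{lie}) and (\ref{phi2}) give
$$
\|f_{j+1}-g_j\|_{E_{j+1},\sigma_{j+1},s_{j+1}}\leq\left(CK_j^{-5}+e^{-K_j^{1/2}}\right)\eps_j+CK_j^{48}\eps_j^2\leq\eps_{j+1}.
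$$
We obtain $u_{j+1}$ by removing the term $\ell=0$ from $f_{j+1}-g_j$, so the induction is complete.

\medskip
By (\ref{ind2}), $f_j$ converges on $\R^6$ to a smooth function $f_\infty$, with
\begin{equation}\label{conv}
\|f_\infty-f_j\|_{C^k(\R^6)}\leq C_k\sum_{i\geq j}K_i^{26+10k}\eps_i .
\end{equation}
Write $\Pi_0f_\infty=F(I)$ and $u_\infty=f_\infty-F(I)$, and let $\Delta=\{I(X);\,|X|\leq R\}$. Then
\begin{equation}\label{close}
\|F-b^r\|_{C^2(\Delta)}\leq K^{-10},\qquad|f_\infty-f|\leq K^{-10}\ \hbox{ on }\R^6 .
\end{equation}

The iteration can be quantized exactly. By (\ref{Sj}) and the choice of $M_0$, Proposition \ref{conj} applies to each $S_j$, with $\eta_j=CK_j^4\eps_j$, and gives maps $\cC_\hbar^{(j)}:\cA(\sigma_j)\to\cA(\sigma_{j+1})$. We have $\sum_j\eta_j\sigma_j^{-M}<\infty$ for every $M$. By the Leibniz rule, the products $\cC_\hbar^{(j)}\cdots\cC_\hbar^{(0)}$ and each of their $\hbar$-derivatives are bounded uniformly in $j$. For the same reason they converge, with all $\hbar$-derivatives, as maps from $\cA(\sigma_0)$ to $S(m_r)$. The limit therefore takes our symbol to a classical symbol with the leading term $f_\infty$. For fixed $\hbar$, the norms of the $S_j^w$ on $L^2$ and on $H(m_r)$ are summable. Hence the products of the $e^{iS_j^w/\hbar}$, and their inverses, converge on both spaces, and the limit operator is similar to $r^{-1}P$.

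The good energies are those for which the whole level set of $F$ is Diophantine:
$$
\cE=\left\{w\in\overline{D(0,4)};\ \ |\ell\cdot\nabla F(I)|+|F(I)-w|\geq2t_\ell\ \hbox{ for all }I\in\Delta,\ 0\neq\ell\in\Z^3\right\}.
$$
This set is compact and independent of $h$. Put $\varrho(X)=\dist(F(I(X)),\cE)$.

Let $|X|\leq R$ and $\varrho(X)\leq(2K_j)^{-4}$. Then $|\ell\cdot\nabla F(I(X))|\geq t_\ell$ for $0<|\ell|\leq K_j$, and we claim that $X\in E_{j+1}$. The real open ball $B(X,3d_0)$ is contained in $E_0$. Suppose that $B(X,3d_i)\subset E_i$ for some $i\leq j$. On this ball $|\omega_i-\nabla F(I(X))|\leq Cd_i$, by (\ref{conv}), so that
$$
|\ell\cdot\omega_i|\geq t_\ell-CK_i^{-5}\geq t_\ell/2,\qquad0<|\ell|\leq K_i .
$$
Hence $B(X,2d_i)\subset U_i$ and $B(X,d_i)\subset E_{i+1}$. Since $3d_{i+1}\leq d_i$, the claim follows.

Thus $X\in E_j$ for the least $j$ such that $\varrho(X)>(2K_j)^{-4}$, and $X$ lies in every $E_j$ if $\varrho(X)=0$. On $E_j$, (\ref{ind1}) and (\ref{conv}) give $|u_\infty|\leq K_j^{-10}$ and $\partial^\beta u_\infty=\Oh(K_j^{-\infty})$ for every $\beta$. The outcome of the iteration is the following.

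\begin{prop}\label{kam}
The operator $r^{-1}P$ is similar to an $\hbar$-pseudodifferential operator $Q$ with a classical symbol in $S(m_r)$. Its principal symbol $f_\infty=F(I)+u_\infty$ satisfies {\rm(\ref{close})}, and for $|X|\leq R$,
$$
|u_\infty|\leq\min(K^{-10},\varrho/2),\qquad\partial^\beta u_\infty=\Oh(\varrho^\infty)\ \hbox{ for every }\beta .
$$
\end{prop}

The next estimate is the point at which the dimension is essential.

\begin{prop}\label{meas}
The area of $D(0,4)\setminus\cE$ is at most $C/(rK)$.
\end{prop}

\begin{proof}
By (\ref{close}), we have $\nabla F=\lambda+\Oh(r)$ and $F''=rA+\Oh(r^2)$ on $\Delta$. Let
$$
Z_\ell=\{I\in\Delta;\ |\ell\cdot\nabla F(I)|<2t_\ell\}.
$$
If $Z_\ell\neq\emptyset$, then $|\ell\cdot\lambda|\leq Cr|\ell|$. By the first half of (\ref{twist}), the unit vector in the direction of $\ell$ is $\pm v+\Oh(r)$. For $I,I'\in Z_\ell$, subtracting the values of $\ell\cdot\nabla F$ gives
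$$
|Av\cdot(I-I')|\leq Ct_\ell/r+Cr|I-I'| .
$$
Let $v'$ span the real kernel of $y\mapsto Av\cdot y$. The second half of (\ref{twist}) gives $|y|\leq C(|Av\cdot y|+|v'\cdot y|)$ for $y\in\R^3$, and therefore
$$
|I-I'|\leq C\left(t_\ell/r+|v'\cdot(I-I')|\right).
$$
Cut $\Delta$ into $\Oh(r/t_\ell)$ slabs of width $t_\ell/r$, orthogonal to $v'$. Each of them meets $Z_\ell$ in a set of diameter $\Oh(t_\ell/r)$. The $2t_\ell$-neighborhood of $F(Z_\ell)$ thus has area $\Oh(t_\ell/r)$. These neighborhoods cover $D(0,4)\setminus\cE$, and $\sum_\ell t_\ell\leq C/K$.
\end{proof}

We now fix $r$ and let $\hbar\to0$. Let $0\leq\chi\leq1$ be a smooth function of $I$, equal to $1$ for $|X|\leq R/2$ and supported in $|X|<R$. Put
$$
\gamma_0=\chi F+10(1-\chi),
$$
and redefine $\varrho$ as $\dist(\gamma_0(I),\cE)$. This bounded function is unchanged for $|X|\leq R/2$. For $|X|\geq R/2$ we have $\Re\gamma_0\geq9$ and $\varrho\geq5$.

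For $\widetilde m=m_r$ or $\widetilde m=1$, let $\cJ(\widetilde m)$ be the space of symbols $a$ such that $\partial^\beta a=\Oh(\widetilde m\varrho^M)$ for all $\beta$ and $M$. It is stable under differentiation and under multiplication by elements of $S(1)$. Let ${\rm Op}\,\cJ(\widetilde m)$ be the class of operators with classical symbols in $S(\widetilde m)$, all of whose terms are in $\cJ(\widetilde m)$. By Proposition \ref{kam}, $f_\infty-\gamma_0(I)\in\cJ(m_r)$.

Let $\vartheta\in C^\infty(\C)$ vanish near $0$ and be equal to $1$ outside the unit disc. Given $a\in S(m_r)$, put
$$
s=i\sum_{\ell\neq0}\frac{\vartheta(\ell\cdot\nabla\gamma_0/t_\ell)}{\ell\cdot\nabla\gamma_0}\,\Pi_\ell(\chi a).
$$
The $\Pi_\ell(\chi a)$ decay rapidly in $\ell$ with all their derivatives, so $s\in C_0^\infty$. We have
$$
a+\{\gamma_0,s\}-\Pi_0(\chi a)=(1-\chi)a+\sum_{\ell\neq0}\big(1-\vartheta(\ell\cdot\nabla\gamma_0/t_\ell)\big)\Pi_\ell(\chi a).
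$$
On the support of the term with index $\ell$ we have $|\ell\cdot\nabla\gamma_0|\leq t_\ell$, and hence $\varrho\geq t_\ell$ by the definition of $\cE$. Every derivative of this term is $\Oh(t_\ell^{M+1})=\Oh(t_\ell\varrho^M)$ for all $M$. It follows that
\begin{equation}\label{hom}
a+\{f_\infty,s\}-\Pi_0(\chi a)\in\cJ(m_r).
\end{equation}

Let $\widehat I_\nu=\frac12(x_\nu^2+\hbar^2D_{x_\nu}^2)$. If $\gamma\in C^\infty(\R^3)$ is constant outside a compact set, then $\gamma(\widehat I)$ has a classical symbol in $S(1)$, with the leading term $\gamma(I)$. Suppose that the terms of order $\leq j$ in the symbol of $Q-\sum_{i\leq j}\hbar^i\gamma_i(\widehat I)$ belong to $\cJ(m_r)$, as they do for $j=0$. Let $a$ be the term of order $j+1$, choose $s$ as above, and put $B_j=(\exp(i\hbar^js))^w$. Then
$$
B_j^{-1}QB_j=Q+\hbar^{j+1}\{f_\infty,s\}^w+\Oh(\hbar^{j+2}).
$$
By (\ref{hom}), this operator has the same property at the order $j+1$, with $\gamma_{j+1}(I)=\Pi_0(\chi a)$. Taking asymptotic sums for the $\gamma_j$ and for the product of the $B_j$, we obtain the full normal form.

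\begin{prop}\label{qnf}
After a further similarity, we have $Q=\cN+\cR$, where $\cR\in{\rm Op}\,\cJ(m_r)$ and
$$
\cN=\gamma(\widehat I;\hbar),\qquad\gamma(I;\hbar)\sim\sum_{j\geq0}\hbar^j\gamma_j(I),
$$
with $\gamma-10$ supported in a fixed compact set.
\end{prop}

The operator $\cN$ is normal. It is diagonal in the Hermite basis, with the eigenvalues $\gamma(\hbar(k+\frac12);\hbar)$, of which $\Oh(\hbar^{-3})$ are different from $10$.

\begin{prop}\label{spec}
Let $0<\delta<1$ and $L\geq5$, and let $\hbar$ be small. The spectrum of $Q$ in $\cE+D(0,\hbar^\delta)$ lies in the $\hbar^L$-neighborhood of $\Spec(\cN)$. Each component of this neighborhood which meets $\cE+D(0,\hbar^\delta)$ contains equally many eigenvalues of $Q$ and of $\cN$.
\end{prop}

\begin{proof}
Let $w_*\in\cE$; all estimates will be uniform in $w_*$. Since $|\gamma_0-w_*|\geq\varrho$, division by $\gamma_0-w_*$ maps $\cJ(\widetilde m)$ into itself. Dividing term by term, we see that every operator in ${\rm Op}\,\cJ(\widetilde m)$ is equal, modulo $\Oh(\hbar^\infty)$, to $\cN-w_*$ times an operator of the same class. In particular,
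$$
Q-w_*=(\cN-w_*)W+\Oh(\hbar^\infty),\qquad W=1+\cR',\quad\cR'\in{\rm Op}\,\cJ(m_r).
$$
The principal symbol of $W$ is $1+(f_\infty-\gamma_0)/(\gamma_0-w_*)$. It is elliptic in $S(m_r)$: for $|X|\leq R/2$ because $|u_\infty|\leq\varrho/2$, and elsewhere by (\ref{far}) and (\ref{close}). Hence $W:H(m_r)\to L^2$ is invertible, and $1-W^{-1}=\cR'W^{-1}\in{\rm Op}\,\cJ(1)$. Dividing $M$ more times, we get
$$
1-W^{-1}=(\cN-w_*)^MW_M+\Oh(\hbar^\infty),\qquad\|W_M\|=\Oh(1).
$$
For $|w-w_*|\leq2\hbar^\delta$ we now have, as operators on $L^2$,
$$
(Q-w)W^{-1}=\cN-w+T(w),\qquad T(w)=(w-w_*)(\cN-w_*)^MW_M+\Oh(\hbar^\infty),
$$
where $T(w)$ is holomorphic in $w$ and of norm $\Oh(\hbar^\delta)$.

Assume that $\dist(w,\Spec(\cN))\geq\hbar^L$, and take $M\geq L/\delta$. For $\zeta\in\Spec(\cN)$, the quotient $|\zeta-w_*|^M/|\zeta-w|$ is bounded. Indeed, it is at most $2|\zeta-w_*|^{M-1}$ if $|\zeta-w_*|\geq4\hbar^\delta$, and at most $(4\hbar^\delta)^M\hbar^{-L}$ otherwise. Since $\cN$ is normal,
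$$
\|(\cN-w)^{-1}T(w)\|=\Oh(\hbar^\delta).
$$
Thus $\cN-w+tT(w)$, $0\leq t\leq1$, is a holomorphic Fredholm family in $D(w_*,2\hbar^\delta)$ which is invertible outside the $\hbar^L$-neighborhood of $\Spec(\cN)$. The components of this neighborhood have diameter $\Oh(\hbar^{L-3})$, so those meeting $D(w_*,\hbar^\delta)$ lie inside the larger disc. By the operator version of Rouch\'e's theorem~\cite{GoSi}, the total multiplicity of the family in each of them is independent of $t$. At $t=1$ it is the number of eigenvalues of $Q$ in the component.
\end{proof}

For fixed $r$, constant factors in the radii $\hbar^\delta$ and $\hbar^L$ do not affect this proof. Theorem \ref{thm1} follows from (\ref{close}) and Propositions \ref{meas} and \ref{spec}, with
$$
\cK=r\big(\cE\cap\overline{D(0,1)}\big),\qquad G(I;h)=r\gamma(I/r;h/r),\qquad\Delta_r=\{rI(X);\ |X|\leq R/2\}.
$$

\section{Proof of Theorem 1.2}

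We keep the rescaled variables. Let $\widetilde\mu$ be a weak limit of $\hbar^3\sum_{w\in\Spec(Q)}\delta_w$ in $D(0,5)$. Let $\mu_0$ be the image under $F$ of the Lebesgue measure on $\Delta$, and let $\mu_1$ be the restriction of $\mu_0$ to $\cE$. The constants below are independent of $r$.

On the convex set $\Delta$, the map $I\mapsto(F(I),v\cdot I)$ is $C^1$-close to an invertible real linear map. Therefore $\mu_0$ has a bounded density, and Proposition \ref{meas} gives
\begin{equation}\label{m01}
(\mu_0-\mu_1)(D(0,4))\leq C/(rK).
\end{equation}
The same remark applies to $\widetilde b(I)=r^{-1}b(rI)$. By (\ref{close}), we have $F=\widetilde b\circ\Xi$, with $\|\Xi-{\rm id}\|_{C^1(\Delta)}\leq CK^{-10}$. The Jacobian of $\Xi$ is $1+\Oh(K^{-10})$, and $\Xi(\Delta)$ differs from $\Delta$ by a set of volume $\Oh(K^{-10})$. So $\mu_0$ differs from the image of $dI|_\Delta$ under $\widetilde b$ by $\Oh(K^{-10})$ in total variation.

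\medskip
The lower bound comes from Section 2. If a cube $\hbar(k+[0,1]^3)$ meets $\Delta\cap F^{-1}(\cE)$, then $\gamma(\hbar(k+\frac12);\hbar)$ is within $\Oh(\hbar)$ of $\cE$. Proposition \ref{spec} assigns to these $k$, injectively, eigenvalues of $Q$ at distance $\Oh(\hbar^2)$ from those values. Testing against non-negative continuous functions, we get
\begin{equation}\label{low}
\widetilde\mu\geq\mu_1 .
\end{equation}

For the upper bound, let $\psi_0(w)=\log_+(3/|w+1|)$. We have $\Re f_\infty\geq-1/2$ for $|X|\leq R$ and $|f_\infty|\geq8$ for $|X|\geq R/2$. Hence $T=3(Q+1)^{-1}$ is a pseudodifferential operator, and the principal symbol $9|f_\infty+1|^{-2}$ of $T^*T$ is less than $1/4$ outside a compact set. By Weyl's inequalities, the modulus of a product of $J$ eigenvalues of $T$ is at most the product of the first $J$ min-max values of $(T^*T)^{1/2}$. Together with the selfadjoint Weyl law, this gives
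$$
\sum_{w\in\Spec(Q)}\psi_0(w)\leq\frac12{\rm tr}\,\log_+(T^*T)=\frac1{(2\pi\hbar)^3}\left(\int\psi_0(f_\infty)\,dX+o(1)\right).
$$
In particular, the counting measures are bounded near $0$. Since $dX=dI\,d\theta$ and $|u_\infty|\leq K^{-10}$ for $|X|\leq R$, we obtain
$$
\int\psi_0\,d\widetilde\mu\leq\int\psi_0\,d\mu_0+CK^{-10}.
$$
By (\ref{m01}), it follows that $\int\psi_0\,d(\widetilde\mu-\mu_1)\leq C/(rK)$. The measure $\widetilde\mu-\mu_1$ is non-negative by (\ref{low}), and $\psi_0\geq\log(3/2)$ on the closed unit disc. Therefore
\begin{equation}\label{fin}
(\widetilde\mu-\mu_1)\big(\overline{D(0,1)}\big)\leq C/(rK).
\end{equation}

Going back to the original variables multiplies all masses by $r^3$, and we find that $|\mu-\mu_b|(D(0,r))\leq Cr^{N+2}$. The counting statement follows, since $\mu_b(\partial\Omega)=0$. Finally, the eigenvalues produced in the proof of (\ref{low}) lie within $\Oh(\hbar)$ of $\cE$. By (\ref{fin}), the number of other eigenvalues in $D(0,r)$ is at most $(Cr^{N+2}+o(1))h^{-3}$. This proves Theorem \ref{thm2}.

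\section{Proof of Theorem 1.3}

The dimension is again arbitrary. We shall show that, for most $h$, a suitable function of $P(h)$ is close to a normal operator with the same eigenvalues.

By (\ref{pot}), we have $|\arg V|\leq\theta_0<\pi/2$ on $\R^n\setminus\{0\}$. We can therefore fix $\phi_0$ with
$$
\pi/4<\phi_0<\pi/2,\qquad2\phi_0+\theta_0<\pi .
$$
For $h=|h|e^{i\phi}$, $|\phi|\leq\phi_0$, the operator $P(h)$ is the $|h|$-quantization of $p(x,e^{i\phi}\xi)$. This symbol takes its values in a sector of opening less than $\pi$, and it satisfies (\ref{sym}) and (\ref{ell}) uniformly in $\phi$, with $m=\langle\xi\rangle^2+\langle x\rangle^\alpha$. The map $(x,\xi)\mapsto(x,e^{i\phi}\xi)$ is $e^{i\phi/2}$ times a canonical map, so the Birkhoff normal form of the symbol is $b(e^{i\phi}I)$.

Apply Proposition \ref{birk}, uniformly in $\phi$, with $N'=N:=2n+9$. Then conjugate successively by operators $(\exp(i|h|^js_j))^w$, $s_j\in C_0^\infty$, which add $\{p,s_j\}$ to $p_{j+1}$. By (\ref{nonres}), the Taylor coefficients of the $s_j$ can be chosen so that each $p_j$, $j<N$, becomes a polynomial in $I$ modulo $\Oh(|X|^{2N})$.

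Now write $h=\tau\hbar$, where $\hbar>0$ is small and $\tau$ belongs to
$$
\Sigma=\{\tau\in\C;\ |\arg\tau|<\phi_0,\ 0<|\tau|<4r\}.
$$
The substitution $X\to|\tau|^{1/2}X$ shows that $P(\tau\hbar)/\tau$ is similar to an $\hbar$-pseudodifferential operator $Q_\tau$. Its symbol is bounded in $S(m_\tau)$, where
$$
m_\tau=\langle X\rangle^2+|\tau|^{\alpha/2-1}|x|^\alpha
$$
is an order function uniformly in $\tau$. Near the origin the principal symbol is close to $\lambda\cdot I$, and elsewhere we have (\ref{ell}). Hence, for fixed $a\geq1$ and small $r$, $Q_\tau+a$ is uniformly elliptic in $S(m_\tau)$, and its inverse has a symbol bounded in $S(\langle X\rangle^{-2})$. By Taylor's formula there is an exponent $M_1$ such that, in $S(\langle X\rangle^{M_1})$ and uniformly in $\theta$,
\begin{equation}\label{tay}
Q_\tau=\lambda\cdot I+\frac\tau2AI\cdot I+\Oh(|\tau|^2+\hbar),\qquad Q_\tau-Q_\tau\circ\Gamma_\theta=\Oh(|\tau|^{N-1}).
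\end{equation}

Fix an integer $M$, large compared with $M_1$ and $n$, and put $g(w)=(w+a)^{-M}$. We choose $a$ so large that $g(w)=g(w')$ implies $w=w'$ whenever $\Re w\geq-2$ and $|w'|\leq2$. The operator $T_\tau=g(Q_\tau)$ has trace norm $\Oh(\hbar^{-n})$, and its symbol is $g(Q_\tau(X;\hbar))+\Oh(\hbar)$ in $S(\langle X\rangle^{-2M})$. Recall that $\|c^w\|_\HS^2=(2\pi\hbar)^{-n}\|c\|_{L^2}^2$. We insert (\ref{tay}) and use the resolvent identity. As $M$ is large, the powers of $\langle X\rangle$ are absorbed, and we obtain
\begin{align}
\hbar^n\|T_\tau\|_\HS^2&=c_0+\Re(c_1\tau)+\Oh(|\tau|^2+\hbar),\label{hs1}\\
\hbar^n\|T_\tau-g(\lambda\cdot\widehat I)\|_\HS^2&=\Oh(|\tau|^2+\hbar^2),\label{hs2}\\
\|T_\tau-T_\tau^0\|&=\Oh(|\tau|^{N-1}).\label{hs3}
\end{align}
Here $c_0$ and $c_1$ are constants, and $T_\tau^0$ is the average over $\theta$ of the operators $e^{i\theta\cdot\widehat I/\hbar}T_\tau e^{-i\theta\cdot\widehat I/\hbar}$. It is diagonal in the Hermite basis.

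Let $\zeta_j(\tau)$ be the non-zero eigenvalues of $T_\tau$, and put $U(\tau)=\hbar^n\sum|\zeta_j(\tau)|^2$. Choose an orthonormal system $e_j$ with $(T_\tau e_j|e_j)=\zeta_j$, by Schur's triangularization. The normal operator $D_\tau=\sum\zeta_j(\,\cdot\,|e_j)e_j$ satisfies
\begin{equation}\label{schur}
\hbar^n\|T_\tau-D_\tau\|_\HS^2=\hbar^n\|T_\tau\|_\HS^2-U(\tau).
\end{equation}

\begin{prop}\label{defect}
For small $r$, and $\hbar$ small enough depending on $r$,
$$
\frac1r\int_r^{2r}\hbar^n\|T_\tau-D_\tau\|_\HS^2\,d\tau\leq Cr^2 .
$$
\end{prop}

\begin{proof}
We first observe that $U$ is subharmonic in $\Sigma$. The operator $T_\tau$ is similar to $\widetilde T_\tau=g(P(\tau\hbar)/\tau)$. The latter is a holomorphic function of $\tau$ with values in the trace class, since the domain of $P(h)$ does not depend on $h$. Jensen's formula gives
$$
U(\tau)=\frac{2\hbar^n}\pi\int_0^\infty\!\!\int_0^{2\pi}\log\left|\det\left(1-t^{-1}e^{is}\widetilde T_\tau\right)\right|ds\;t\,dt,
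$$
and the inner integral is a continuous subharmonic function of $\tau$.

Next we estimate (\ref{schur}) at the point $\tau_0=\hbar^{1/2}$. There, (\ref{hs3}) is $\Oh(\hbar^{n+4})$. The normal operator $T^0=T_{\tau_0}^0$ has trace norm $\Oh(\hbar^{-n})$, and hence $\Oh(\hbar^{-n-1})$ eigenvalues of modulus at least $\hbar/2$. Consider the neighborhood of $\Spec(T^0)$ of radius $C\hbar^{n+4}$, with $C$ large. A component of it that contains an eigenvalue of modulus at least $\hbar$ has diameter $\Oh(\hbar^3)$. By homotopy, it contains equally many eigenvalues of $T^0$ and of $T_{\tau_0}$. The eigenvalues of modulus less than $\hbar$ contribute $\Oh(\hbar^{1-n})$ to $\|T^0\|_\HS^2$. It follows that
\begin{equation}\label{start}
U(\tau_0)\geq\hbar^n\|T^0\|_\HS^2-C\hbar\geq\hbar^n\|T_{\tau_0}\|_\HS^2-C'\hbar .
\end{equation}

Let $\kappa=\pi/(2\phi_0)$, so that $1<\kappa<2$. For suitable constants $C_2\gg C_1\gg1$, independent of $r$, the harmonic function
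$$
H(\tau)=C_2r^{2-\kappa}\Re\tau^\kappa-C_1\Re\tau^2
$$
satisfies $H\geq|\tau|^2$ in $\Sigma$. Indeed, both terms are non-negative near the two boundary rays, where the second is at least $|\tau|^2$ because $\cos2\phi_0<0$. Elsewhere the first term dominates. By (\ref{hs1}), if $C_3$ is large, the superharmonic function
$$
Y(\tau)=c_0+\Re(c_1\tau)+C_3(H(\tau)+\hbar)-U(\tau)
$$
majorizes (\ref{schur}), and is therefore non-negative. Since $\hbar=\tau_0^2$, (\ref{hs1}) and (\ref{start}) give
$$
Y(\tau_0)\leq Cr^{2-\kappa}\tau_0^\kappa .
$$

If $Y\geq0$ is superharmonic in the unit disc and $J$ is a compact segment in it, then
$$
\int_JY\leq C_J\frac{Y(\zeta_0)}{1-|\zeta_0|},\qquad|\zeta_0|<1 .
$$
For harmonic $Y$ this is Harnack's inequality. For a Green potential it follows from the bounds ${\cal G}(\zeta_0,y)\geq c(1-|\zeta_0|)(1-|y|)$ and $\int_J{\cal G}(\cdot,y)\leq C(1-|y|)$ on the Green function. The general case follows from the Riesz decomposition.

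In the variable $\zeta=(\tau/r)^\kappa$, the sector $\Sigma$ contains the disc $D(2^\kappa,2^\kappa)$. The interval $[r,2r]$ becomes the segment $[1,2^\kappa]$, and $\tau_0$ becomes a point at distance $(\tau_0/r)^\kappa$ from the boundary of the disc. Hence
$$
\frac1r\int_r^{2r}Y\,d\tau\leq C(r/\tau_0)^\kappa\,Y(\tau_0)\leq C'r^2 .
$$
\end{proof}

To finish, take $\hbar=h_0/r$. As $\tau$ runs through $[r,2r]$, $h=\tau\hbar$ runs through $[h_0,2h_0]$. Define $\Psi$ by $\Psi(g(w))=\psi(\tau w/r)$ for $|w|\leq2$, and by $\Psi=0$ elsewhere. This function vanishes in a fixed neighborhood of $0$, and ${\rm Lip}(\Psi)\leq C\,{\rm Lip}(\psi)$. The spectra of $P(h)$ and of $\lambda\cdot\widehat I$ lie in the right half plane. By the choice of $a$, we therefore have, with $D'=g(\lambda\cdot\widehat I)$,
$$
{\rm tr}\,\Psi(D_\tau)=\sum_{z\in\Spec(P(h))}\psi(z/r),\qquad{\rm tr}\,\Psi(D')=\sum_{k\in\N^n}\psi\left(\frac hr\,\lambda\cdot(k+\tfrac12)\right).
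$$
Both $\Psi(D_\tau)$ and $\Psi(D')$ have rank $\Oh(\hbar^{-n})$. Taking matrix elements between orthonormal eigenbases of the two normal operators, we also see that
$$
\|\Psi(D_\tau)-\Psi(D')\|_\HS\leq{\rm Lip}(\Psi)\,\|D_\tau-D'\|_\HS .
$$
Consequently,
$$
\hbar^n\left|{\rm tr}\,\Psi(D_\tau)-{\rm tr}\,\Psi(D')\right|\leq C\,{\rm Lip}(\psi)\left(\hbar^n\|D_\tau-D'\|_\HS^2\right)^{1/2}.
$$
By (\ref{hs2}), Proposition \ref{defect}, and the Cauchy--Schwarz inequality, the average of the right hand side over $\tau\in[r,2r]$ is at most $Cr\,{\rm Lip}(\psi)$ for small $\hbar$. Since $\hbar\leq h/r\leq2\hbar$, and $(h/r)^n\,{\rm tr}\,\Psi(D')$ is a Riemann sum for $\int_{\R^n_+}\psi(\lambda\cdot I)\,dI$, Theorem \ref{thm3} follows.

\end{document}
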